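# The chromatic vanishing conjecture holds for $n\le p$ and is false in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** The chromatic vanishing conjecture says that the inclusion of the Witt vectors in the Lubin–Tate ring induces an isomorphism on the continuous cohomology of the Morava stabilizer group. It was known for heights $n\le 2$, and rationally. We prove it, integrally and mod $p$, for all $n\le p$. We also show that it fails at every prime: at height $p(p-1)$ for odd $p$, and at height $4$ for $p=2$.

## 1. Introduction

Let $E$ be the Lubin–Tate spectrum of height $n$ at the prime $p$, so that $E_0=\mathbb W[[u_1,\dots,u_{n-1}]]$ with $\mathbb W=W(\mathbb F_{p^n})$. Let $G=\mathcal O_D^\times$ be the Morava stabilizer group, where $D$ is the division algebra of invariant $1/n$ over $\mathbb Q_p$. Put $\mathbb G_n=G\rtimes \mathrm{Gal}(\mathbb F_{p^n}/\mathbb F_p)$. Devinatz and Hopkins [DH] constructed the spectral sequence
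$$H^s(\mathbb G_n,E_t)\Longrightarrow \pi_{t-s}L_{K(n)}S^0, \tag{1}$$
and Quick [Q] realized it as the homotopy fixed point spectral sequence of a continuous action on a profinite spectrum. To use it one must compute its $E_2$-term. For $t=0$ there is a prediction at all heights.

**Chromatic vanishing conjecture** ([BGH, Conj. 1.1.4]; see also [B+, Conj. 1.1] and [BB, Conj. 3.31]). *For all $n$ and $p$, the maps*
$$H^*(\mathbb G_n,\mathbb W)\to H^*(\mathbb G_n,E_0),\qquad H^*(\mathbb G_n,\mathbb F_{p^n})\to H^*(\mathbb G_n,E_0/p) \tag{2}$$
*are isomorphisms.*

### Previous results

The case $n=1$ is a tautology. The case $n=2$ is known by explicit computation. It is due to Shimomura–Yabe [SY] for $p\ge5$, to Henn–Karamanov–Mahowald and Goerss–Henn–Mahowald [HKM, GHM] for $p=3$, and to Beaudry–Goerss–Henn [BGH] for $p=2$. Peterson and VanKoughnett [PV] recently redid the large-prime computation and noted the lack of a conceptual explanation.

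There are two results at all heights. Barthel, Schlank, Stapleton and Weinstein [BSSW] proved that the first map in (2) is split injective with torsion cokernel. A recent preprint of OpenAI [O, §1.2] proves:

> **(F)** The group $H^s(G,E_{2t}/p)$ is finite for all $n,p,s,t$.

To my knowledge the conjecture had not been decided for any pair $(n,p)$ with $n\ge3$.

### New results

**Theorem A.** *If $n\le p$, both maps in (2) are isomorphisms.*

**Theorem B.** *Let $n=p(p-1)$ if $p$ is odd, and let $n=4$ if $p=2$. Then neither map in (2) is an isomorphism.*

**Corollary C.**

1. *If $n<p$, there are ring isomorphisms $H^*(G,\mathbb F_p)\cong H^*(GL_n(\mathbb Z_p),\mathbb F_p)$ and $H^*(G,E_0/p)\cong H^*(GL_n(\mathbb Z_p),\mathbb F_{p^n})$.*
2. *If $p>n+1$, then $H^*(\mathbb G_n,E_0)$ is an exterior algebra over $\mathbb Z_p$ on classes of degrees $1,3,\dots,2n-1$.*
3. *If in addition $2(p-1)>n^2$, then $\bigoplus_{s=0}^{n^2}\pi_{-s}L_{K(n)}S^0$ is this exterior algebra.*

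Statement (F) is used only in the boundary case $n=p$ of Theorem A. The case $n=p=2$ is quoted from [BGH]. Parts 2 and 3 of Corollary C use the computation of $H^*(GL_n(\mathbb Z_p),\mathbb F_p)$ in [DL]. I do not decide the conjecture for the remaining pairs with $n>p$.

### Method

For Theorem B we divide $G$ by its centre. At the stated heights the quotient contains a subgroup $(\mathbb Z/p)^2$ with small centralizer. We detect extra cohomology on this subgroup, using Quillen's stratification theory and a quasi-canonical lifting in the style of Gross [Gr].

For Theorem A we start, as [BSSW] do, from the isomorphism between the Lubin–Tate and Drinfeld towers. Together with [CDN], it shows that the mod $p$ étale cohomology of Lubin–Tate space modulo $G$ is built from Tate twists. For $n\le p$, prismatic cohomology converts this into the statement that Frobenius is bijective on $H^*(G,E_0/p)$. But Frobenius is topologically nilpotent on the maximal ideal, so the cohomology of that ideal vanishes.

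### Conventions

All group cohomology is continuous. We use the following results of Lazard [La] on a compact $p$-adic Lie group $\Gamma$. The ring $\mathbb F_p[[\Gamma]]$ is noetherian. Cohomology with finite coefficients is finite, so it commutes with inverse limits of finite modules. There are arbitrarily small open normal uniform subgroups, and these are torsion-free Poincaré duality groups.

Put $d=n-1$, $k=\overline{\mathbb F}_p$, $W=W(k)$, $A=W[[u_1,\dots,u_d]]$ and $\bar A=A/p$. Let $\mathfrak m_0\subset E_0/p$ and $\mathfrak m\subset\bar A$ be the maximal ideals. Let $C$ be a completed algebraic closure of $K=W[1/p]$, with valuation normalized by $v(p)=1$. For complexes, quotients and limits are derived.

**Lemma 1.1.** *Fix $(n,p)$. The following are equivalent: the first map in (2) is an isomorphism; the second is an isomorphism; $H^*(G,\mathfrak m_0)=0$; $H^*(G,\mathfrak m)=0$.*

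*Proof.* The module $Q=E_0/\mathbb W$ is $p$-torsion-free, and $Q/p\cong\mathfrak m_0$. The first two conditions say that $H^*(\mathbb G_n,Q)=0$ and $H^*(\mathbb G_n,Q/p)=0$. On these modules Galois descent gives $H^*(G,-)=\mathbb W\otimes_{\mathbb Z_p}H^*(\mathbb G_n,-)$. The groups $H^s(G,Q)$ are pro-$p$. So they all vanish exactly when $p$ acts invertibly on them, that is, when $H^*(G,Q/p)=0$. Each of the last two conditions says that the towers of finite groups $\{H^s(G,\mathfrak m_0/\mathfrak m_0^j)\}_j$ are pro-zero. ∎

## 2. Proof of Theorem B

This section is independent of the later ones, and its notation is local to it.

### 2.1. A non-vanishing criterion

We use the following consequence of [Qu, Thm. 7.1 and Prop. 11.2].

> **(Qu)** Let $\Pi$ be a finite group and $H$ a subgroup. Let $V\subset \Pi$ be an elementary abelian $p$-subgroup that is not conjugate to a subgroup of $H$. Then some class of even degree in $H^*(\Pi,\mathbb F_p)$ restricts to zero on $H$ and to a non-nilpotent class on $V$.

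Indeed, for each elementary abelian subgroup of $H$ there is a class that is nilpotent on it but not on $V$. A high power of the product of these classes works.

**Proposition 2.1.** *Let $\Gamma$ be a compact $p$-adic Lie group, and let $V$ be an elementary abelian $p$-subgroup with centralizer $Z$. Suppose that $Z$ has a finite central subgroup $\Theta$, of order prime to $p(p-1)$, such that $Z/\Theta$ is pro-$p$. Put $F=\Theta V$.*

*Let $Q$ be a profinite $\mathbb F_p[[\Gamma]]$-module. Suppose there are $y\in Q^F$ and a continuous $F$-invariant functional $\lambda:Q\to\mathbb F_p$ with $\lambda(y)=1$. Then $H^*(\Gamma,Q)\ne0$.*

*Proof.* Suppose that $H^*(\Gamma,Q)=0$. For an open subgroup $\Gamma'\supset V$, call a class of even degree in $H^*(\Gamma',\mathbb F_p)$ *good* if its restriction to $V$ is not nilpotent. Products of good classes are good, since $H^*(V,\mathbb F_p)$ is a domain modulo nilpotents. Call $\Gamma'$ *null* if some good class annihilates $H^*(\Gamma',Q)$.

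*Step 1: every open subgroup $\Gamma'\supset Z$ is null.* For $g\in\Gamma$ put $\Gamma'_g=\Gamma'\cap g\Gamma'g^{-1}$, and define
$$\iota_g:\Gamma'_g\to\Gamma'\times\Gamma',\qquad h\mapsto(h,g^{-1}hg).$$
If $(h_1,h_2)\in\Gamma'\times\Gamma'$ conjugates $\iota_1(V)$ into the image of $\iota_g$, then $h_1^{-1}gh_2\in Z$, and so $g\in\Gamma'$.

Now let $g\notin\Gamma'$. By compactness, the same non-conjugacy holds in some finite quotient of $\Gamma'\times\Gamma'$ into which $\iota_1(V)$ injects. By (Qu) there is a class $\kappa_g\in H^*(\Gamma'\times\Gamma',\mathbb F_p)$ such that $\iota_g^*\kappa_g=0$ and $\iota_1^*\kappa_g$ is good. Let $\kappa$ be the product of the $\kappa_g$ over representatives of the nontrivial double cosets. By the Künneth formula, write $\kappa=\sum_j a_j\times b_j$.

For $x\in H^*(\Gamma',Q)$, the double coset formula and the projection formula give
$$\sum_j a_j\cdot\mathrm{res}^\Gamma_{\Gamma'}\mathrm{cor}^\Gamma_{\Gamma'}(b_jx)=\sum_{g\in\Gamma'\backslash\Gamma/\Gamma'}\mathrm{cor}_{\Gamma'_g}^{\Gamma'}\bigl(\iota_g^*\kappa\cdot (g_*x)|_{\Gamma'_g}\bigr)=\iota_1^*\kappa\cdot x .$$
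The left side is zero because $H^*(\Gamma,Q)=0$.

*Step 2: if $\Gamma'$ is null and $\Gamma''\supset V$ is normal of index $p$ in $\Gamma'$, then $\Gamma''$ is null.* We have $H^*(\Gamma'',Q)=H^*(\Gamma',\mathbb F_p[\Gamma'/\Gamma'']\otimes Q)$. This coefficient module has a filtration with $p$ graded pieces, each isomorphic to $Q$. So if $a$ annihilates $H^*(\Gamma',Q)$, then $a^p$ annihilates $H^*(\Gamma'',Q)$.

*Step 3: a contradiction.* Choose an open normal uniform subgroup $U\subset\Gamma$ that fixes $\lambda$, and put $\Gamma_0=FU=U\rtimes F$. The subgroup $\Theta U$ is normal in $ZU$, and the quotient is a finite $p$-group. Hence $\Gamma_0$ is reached from $ZU$ by a chain of normal inclusions of index $p$. By Steps 1 and 2, some good class $a$ annihilates $H^*(\Gamma_0,Q)$.

Let $P=\mathbb F_p[[\Gamma_0/F]]$. The element $y$ and the functional $\lambda$ give $\Gamma_0$-maps $P\to Q\to\mathbb F_p$ whose composite is the augmentation. The module $P$ is free of rank one over $\mathbb F_p[[U]]$. By Poincaré duality, $H^s(U,P)=0$ for $s\neq m:=\dim U$, and the augmentation induces an isomorphism $H^m(U,P)\cong H^m(U,\mathbb F_p)\cong\mathbb F_p$. The group $F$ acts trivially on this line, because $|F|$ is prime to $p-1$. By Hochschild–Serre, the composite
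$$H^*(\Gamma_0,P)\to H^*(\Gamma_0,Q)\to H^*(\Gamma_0,\mathbb F_p)\xrightarrow{\text{edge}}H^{*-m}(F,\mathbb F_p)$$
is an isomorphism. Thus $a$ annihilates $H^*(\Gamma_0,P)$, which is free of rank one over $H^*(F,\mathbb F_p)$ acting by inflation.

By Shapiro's lemma, $H^*(\Gamma_0,P)=\varprojlim_{U'}H^*(FU',\mathbb F_p)$, where $U'$ runs over the open normal subgroups of $\Gamma_0$. A class that vanishes on $F$ vanishes on $FU'$ for small $U'$, so it acts as zero on this limit. Therefore $a$ acts as the inflation of $a|_F$. Since $a|_F\neq0$, this is a contradiction. ∎

### 2.2. The subgroup

Let $n$ be as in Theorem B. The centre $\mathbb Z_p^\times$ of $G$ acts trivially on $E_0$. Put $\Gamma=G/\mathbb Z_p^\times$.

Define a field $L=\mathbb Q_p(\alpha,\beta)$ of degree $n$ by the table below. Write $\pi$ for a uniformizer, $e$ for the ramification index and $q$ for the order of the residue field. The table also defines a subgroup $\Theta\subset\mathcal O_L^\times$ and a lattice $\Sigma\supset\mathcal O_L$.

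| | $\alpha$ | $\beta$ | $e$ | $q$ | $\Theta$ | $\Sigma$ |
|---|---|---|---|---|---|---|
| $p$ odd | $\zeta_p$ | $(1+p)^{1/p}$ | $p(p-1)$ | $p$ | $1$ | $\mathcal O_L+\mathbb Z_p\pi^{-2}$ |
| $p=2$ | $i$ | $\sqrt{-3}$ | $2$ | $4$ | $\mu_3$ | $\mathcal O_L+\frac12\mathbb Z_2[i]$ |

For odd $p$, the elements $\alpha-1$ and $\beta-1$ are roots of Eisenstein polynomials of degrees $p-1$ and $p$. Hence $L$ is totally ramified of degree $n$, and $\alpha\equiv\beta\equiv1\bmod\pi^2$. For $p=2$ we have $\beta\equiv 1\bmod 2$. In both cases $\Sigma$ is stable under $\alpha$ and $\beta$, and $[\Sigma:\mathcal O_L]=q$.

Let $\mathcal F$ be the Lubin–Tate formal $\mathcal O_L$-module with $[\pi](X)=\pi X+X^q$. As a formal group it has height $n$. Identify its special fibre over $k$ with the Honda formal group. This gives an embedding $L\subset D$ and a local homomorphism $x_0:E_0\to\mathcal O_{LK}\subset\mathcal O_C$ that is invariant under $\mathcal O_L^\times$.

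The elements $\alpha$ and $\beta$ generate a subgroup $V\cong(\mathbb Z/p)^2$ of $\Gamma$. Let $Z$ be its centralizer. If $g\in G$ maps into $Z$, then conjugation by $g$ multiplies $\alpha$ and $\beta$ by $p$-th roots of unity in $\mathbb Z_p$.

- For odd $p$, this forces $g\in\mathcal O_L^\times$. So $Z=\mathcal O_L^\times/\mathbb Z_p^\times$, which is pro-$p$.
- For $p=2$, the element $g$ normalizes $L$. It acts trivially on the residue field of $D$, so it commutes with $\mu_3$. Thus $\Theta$ is central in $Z$, and $\mathcal O_L^\times/\mathbb Z_2^\times$ has index at most $2$ in $Z$. So $Z/\Theta$ is pro-$2$.

Hence $(\Gamma,V,\Theta)$ satisfies the hypotheses of Proposition 2.1.

### 2.3. A second fixed point

Identify the torsion points of $\mathcal F$ with $L/\mathcal O_L$. A point of *level* $j\geq1$, meaning one with annihilator $(\pi^j)$, has valuation
$$\nu_j=\frac1{e(q-1)q^{j-1}}.$$
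Let $H=\Sigma/\mathcal O_L$. By [Lu], the series $f(X)=\prod_{h\in H}(X+_{\mathcal F}h)$ is an isogeny from $\mathcal F$ to a formal group $\mathcal F'$ over the integers of a finite extension of $K$.

The series $f$ reduces to $X^q$, and the special fibre of $\mathcal F$ with its $\mathcal O_L$-action is defined over $\mathbb F_q$. So $\mathcal F'$ has the same special fibre as $\mathcal F$. Moreover, $\alpha$ and $\beta$ descend to automorphisms of $\mathcal F'$ with unchanged reductions. Hence $\mathcal F'$ is classified by a $V$-invariant local homomorphism $x_1:E_0\to\mathcal O_C$.

**Lemma 2.2.** *There is a $\Theta$-invariant element $w$ of the maximal ideal of $E_0$ with $v(x_1w)\le p^{-2}<v(x_0w)$.*

*Proof.* The $p$-torsion points of $\mathcal F'$ are the $f(t)$ for $t\in p^{-1}\Sigma/\Sigma$. Let $\ell$ be the largest level of an element of $p^{-1}\Sigma$, and let $m$ be the number of classes modulo $\Sigma$ of that level. From the table,
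$$(\ell,m)=(n+2,\ p^{n-1}(p-1))\ \text{ for odd }p,\qquad (\ell,m)=(4,8)\ \text{ for }p=2.$$
The elements of $H$ have level at most $2<\ell$. So these $m$ points have valuation $q\nu_\ell$, and all other $p$-torsion points have larger valuation. The $m$-th elementary symmetric function of the $p$-torsion points therefore has valuation
$$mq\nu_\ell=\frac1{p^2(p-1)}\ \text{ for odd }p,\qquad mq\nu_\ell=\frac1{12}\ \text{ for }p=2.$$
Up to sign, this symmetric function is $x_1(u)$, where $u$ is a non-leading coefficient of the Weierstrass polynomial of the universal $p$-series. In particular $u$ lies in the maximal ideal of $E_0$.

For odd $p$, take $w=u$. Then $v(x_1w)<p^{-2}$ and $v(x_0w)\ge1/e>p^{-2}$.

For $p=2$, the maximal ideal is the direct sum of its $\Theta$-eigenspaces. Some eigencomponent $u'$ of $u$ has $v(x_1u')\le1/12$. Take $w=u'^3$. Then $v(x_1w)\le1/4$ and $v(x_0w)\ge3/2$. ∎

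### 2.4. End of the proof

Let $\tilde y=\prod_{g\in V}gw$. This element is invariant under $\Theta V$. Let $\mathfrak a\subset E_0$ be the ideal generated by all $ga-a$ with $g\in V$ and $a\in E_0$. Both $x_0$ and $x_1$ kill $\mathfrak a$, and $x_j(\tilde y)=x_j(w)^{p^2}$.

Suppose that $\tilde y\equiv ph\pmod{\mathfrak a}$ for some $h\in E_0$. Lemma 2.2 gives $v(x_1h)\le0$, so $h$ is a unit. It also gives $v(x_0h)>0$, so $h$ is not a unit. Hence $\tilde y$ is nonzero in $E_0/(p,\mathfrak a)$.

The group $V$ acts trivially on this profinite vector space. Choose a continuous functional on it with value $1$ at $\tilde y$, average it over $\Theta$, and pull it back to $\mathfrak m_0$. Let $y\in\mathfrak m_0$ be the image of $\tilde y$. Proposition 2.1 now gives $H^*(\Gamma,\mathfrak m_0)\neq0$.

Let $s$ be minimal with $H^s(\Gamma,\mathfrak m_0)\ne0$. In the spectral sequence
$$H^a(\Gamma,\mathfrak m_0)\otimes H^b(\mathbb Z_p^\times,\mathbb F_p)\Longrightarrow H^{a+b}(G,\mathfrak m_0),$$
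all columns with $a<s$ vanish. So $H^s(G,\mathfrak m_0)\cong H^s(\Gamma,\mathfrak m_0)\ne0$. Theorem B follows from Lemma 1.1. ∎

## 3. The generic fibre

From now on $p$ is odd and $1\le d\le p-1$.

Let $\mathcal G=\mathrm{Gal}(\bar K/K)$, with cyclotomic character $\chi$ and mod $p$ cyclotomic character $\bar\chi$. Let $O=\mathcal O_{C^\flat}$. Fix $z\in O$ with $O/z=\mathcal O_C/p$; we make a specific choice in §4.1. Choose compatible rational powers of $z$. An $O$-module is *almost zero* if it is killed by $z^\epsilon$ for all $\epsilon>0$.

Let $X$ be the rigid generic fibre of $\mathrm{Spf}\,A$, an open polydisc. Let $\mathcal H$ be Drinfeld's symmetric space of dimension $d$ over $\mathbb Q_p$, and put $J=GL_n(\mathbb Z_p)$. We use two results.

**The two towers** (Faltings; Scholze–Weinstein [SW, Thm. 7.2.3]; see [BSSW, §3]). There is an isomorphism of v-stacks $[X/G]\cong[\mathcal H_K/J]$ over $K$. Let $\mathcal Y$ be the base change of this stack to $C$.

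**Cohomology of $\mathcal H$** ([CDN], the two theorems of its introduction). Let $\mathrm{Sp}_t$, for $0\le t\le d$, be the generalized Steinberg representations of $GL_n(\mathbb Q_p)$. They are smooth and admissible. Let $\mathfrak H$ be the standard semistable model of $\mathcal H_C$, and let $A\Omega=L\eta_\mu R\nu_*\mathbb A_{\inf}$ be the complex of [BMS]. There are $GL_n(\mathbb Q_p)\times\mathcal G$-equivariant isomorphisms
$$H^t(\mathcal H_C,\mathbb F_p(t))\cong \mathrm{Sp}_t(\mathbb F_p)^*,\qquad H^t(\mathfrak H,A\Omega\{t\})\cong A_{\inf}\widehat\otimes\,\mathrm{Sp}_t(\mathbb Z_p)^*, \tag{3}$$
and these groups vanish for $t>d$.

We also use a formal property of $L\eta$ [BMS, Lemma 6.9].

> **(L)** The cone of $A\Omega\to R\nu_*\mathbb A_{\inf}$ lies in degrees $\geq -1$. Its $i$-th cohomology sheaf is killed by a power of $\mu$ that depends only on $i$.

Modulo $p$, the element $\mu$ is a pseudo-uniformizer of $O$. Put $T^i=H^i(\mathcal Y,\mathbb F_p)$.

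**Proposition 3.1.**

(a) *There is a $\mathcal G$-equivariant spectral sequence $E_2^{s,t}\Rightarrow T^{s+t}$, concentrated in the rows $0\le t\le d$, with $E_2^{s,0}=H^s(J,\mathbb F_p)$. The group $\mathcal G$ acts on $E_2^{s,t}$ by $\bar\chi^{-t}$.*

(b) *Each $T^i$ is finite, and $T^i\otimes C^\flat\to H^i(\mathcal Y,\mathcal O^{\flat+})[1/z]$ is an isomorphism.*

*Proof.* Let $\Lambda=\mathbb F_p[[J]]$. Choose a resolution $P_\bullet\to\mathbb F_p$ by finite free $\Lambda$-modules. Write $\mathcal H_C$ as an increasing union of $J$-stable affinoids $U_j$.

Let $\mathcal F$ be one of the étale sheaves $\mathbb F_p$ and $\mathcal O^{\flat+}/z^m$. Then $R\Gamma(U_j,\mathcal F)$ is a complex of smooth $J$-representations. Applying $\mathrm{Hom}_\Lambda(P_\bullet,-)$ to it gives $R\Gamma([U_j/J],\mathcal F)$. Passing to the limit over $j$ and $m$ gives spectral sequences
$$\mathrm{Ext}^s_\Lambda(\mathbb F_p,H^t(\mathcal H_C,\mathcal F))\Longrightarrow H^{s+t}(\mathcal Y,\mathcal F),\qquad \mathcal F=\mathbb F_p,\ \mathcal O^{\flat+}. \tag{4}$$
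The first of these, together with (3), proves (a).

Write $\mathrm{Sp}_t=\mathrm{Sp}_t(\mathbb F_p)$. By (3) and (L), there is a $J$-equivariant isomorphism
$$H^t(\mathcal H_C,\mathcal O^{\flat+})[1/z]\cong \mathrm{Hom}(\mathrm{Sp}_t,O)[1/z].$$
It is automatically $\Lambda$-linear. To see this, let $J'\subset J$ be open and normal. The kernel of $\Lambda\to\mathbb F_p[J/J']$ is generated by finitely many elements $g-1$ with $g\in J'$. So for any $\Lambda$-structure on the right side that extends the $J$-action, the restriction of $\lambda f$ to $\mathrm{Sp}_t^{J'}$ is determined by the $J$-action. These subspaces exhaust $\mathrm{Sp}_t$.

Next, we have
$$\mathrm{Ext}^s_\Lambda(\mathbb F_p,\mathrm{Hom}(\mathrm{Sp}_t,O))=\mathrm{Hom}(\mathrm{Tor}_s^\Lambda(\mathrm{Sp}_t,\mathbb F_p),O).$$
The dual of the Tor group is $H^s(J,\mathrm{Sp}_t^*)$. By admissibility, $\mathrm{Sp}_t^*$ is finitely generated over $\Lambda$. Its cohomology is therefore finite for an open normal uniform subgroup, by Poincaré duality, and hence finite for $J$. Inverting $z$ in (4) shows that $\mathcal V^i=H^i(\mathcal Y,\mathcal O^{\flat+})[1/z]$ is finite-dimensional over $C^\flat$.

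Frobenius $\varphi$ is bijective on $\mathcal V^i$. By Lang's theorem, $\varphi-1$ is surjective and $\mathcal V^i=(\mathcal V^i)^{\varphi=1}\otimes C^\flat$. Finally, consider the exact sequences
$$0\to\mathbb F_p\to z^{-a}\mathcal O^{\flat+}\xrightarrow{\varphi-1}z^{-pa}\mathcal O^{\flat+}\to0.$$
The colimit over $a$ of their long exact sequences gives $T^i=(\mathcal V^i)^{\varphi=1}$. ∎

## 4. Prismatic cohomology of Lubin–Tate space modulo $G$

### 4.1. The base prism

We use a prism from [BL, §3.8]. Give $W[[q-1]]$ the Frobenius lift with $q\mapsto q^p$, and let $a\in\mathbb Z_p^\times$ act by $q\mapsto q^a$. Put
$$z=\prod_{\zeta\in\mu_{p-1}}(q^\zeta-1),\qquad B=W[[q-1]]^{\mu_{p-1}}=W[[z]].$$
At $q=\zeta_p$ we have $z=p$. Thus $(B,(z-p))$ is a prism with quotient $W$, and $\mathcal G$ acts on it through $\chi$. There are $\mathcal G$-equivariant maps of prisms
$$B\to(W,(p)),\quad q\mapsto1;\qquad\qquad B\to(A_{\inf},\ker\theta),\quad q\mapsto[\varepsilon^{1/p}].$$
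Here $\varepsilon=(1,\zeta_p,\dots)$, and $\mathcal G$ acts trivially on $W$. The second map embeds $S=B/p=k[[z]]$ in $O$. This fixes the element $z$ of §3.

Choose $\gamma\in\mathcal G$ with $\chi(\gamma)=1+p$. Put $t=q-1$. Modulo $p$ we have $\gamma t=t+t^p+t^{p+1}$ and $z=-t^{p-1}+\cdots$. Hence $\gamma z-z=t^{2p-2}+\cdots$, that is,
$$\gamma z\equiv z+z^2\pmod{z^3}\quad\text{in }S. \tag{5}$$

### 4.2. Results from Bhatt–Scholze

Let $(B',I)$ be one of our three prisms, and let $R$ be a $p$-complete $B'/I$-algebra. Let $\Delta_{R/B'}$ be its derived prismatic cohomology [BS, Construction 7.6], and put $\mathcal D(R)=\Delta_{R/B'}/p$. This is functorial, has a Frobenius $\varphi$, and commutes with completed base change of prisms. We trivialize Breuil–Kisin twists using $z-p$. Cotangent complexes are $p$-completed. We use four facts.

**(P1)** [BS, Thm. 4.11, Prop. 4.15] The $R$-algebra $\Delta_{R/B'}/I$ has a natural multiplicative exhaustive increasing filtration with graded pieces $\wedge^tL_{R/(B'/I)}[-t]$. Its step $\mathrm{Fil}_1$ is $L_{R/B'}[-1]$.

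**(P2)** [BS, Thm. 5.2] Over $(W,(p))$, the complex $\mathcal D(R)$ is the derived de Rham complex of $R/k$, up to a Frobenius twist of $k$. The map $\varphi$ is induced by the Frobenius of $R$.

**(P3)** [BS, Thm. 15.3, Cor. 15.5] Over $A_{\inf}$, let $R$ be smooth of relative dimension $d$ over $\mathcal O_C$. There is a natural map $\mathcal D(R)\to\varphi^*\mathcal D(R)$ whose composites with the linearized Frobenius are both $z^d$. Also, the composite $\mathcal D(R)\xrightarrow{\varphi}\mathcal D(R)\to\mathcal D(R)/z$ factors naturally through $R/p\to\mathcal D(R)/z$.

Both maps come from the Nygaard filtration, which is defined for all $R$. The assertions say that $\varphi:\mathcal N^{\ge d}\to I^d\Delta$ is an equivalence and that $\mathrm{gr}^0_{\mathcal N}=R$. So they also hold, naturally, for $p$-completed filtered colimits of such $R$.

**(P4)** [BS, Thm. 17.2] Over $A_{\inf}$ there is a natural $\varphi$-equivariant map $\mathcal D(R)\to R\Gamma_v((\mathrm{Spf}R)_C,\mathcal O^{\flat+})$. For smooth $R$ it is, up to a Frobenius twist, obtained from $A\Omega\to R\nu_*\mathbb A_{\inf}$ by reducing mod $p$ and taking global sections.

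### 4.3. Two complexes

For $j\ge1$, let $A_j=\mathcal O_C\langle u_1/p^{1/j},\dots,u_d/p^{1/j}\rangle$. Its generic fibre $X_j$ is a closed polydisc, stable under $G$ and $\mathcal G$, and $X_C=\bigcup_j X_j$. The action of $G$ defines cosimplicial rings of continuous functions
$$R^m=\mathrm{Map}(G^m,A),\qquad R_j^m=\mathrm{Map}(G^m,A_j).$$
Here $A$ has its maximal-ideal topology and $A_j$ has its $p$-adic topology. Using the prism $B$ for $R^m$ and $A_{\inf}$ for $R^m_j$, define
$$M=\mathrm{Tot}\,\mathcal D(R^\bullet),\qquad M_\infty=\varprojlim_j\mathrm{Tot}\,\mathcal D(R_j^\bullet).$$
These are derived $z$-complete complexes over $S$ and $O$ respectively. There is a natural map $M\to M_\infty$ compatible with $\varphi$ and $\mathcal G$. Put $\Omega^t=\Omega^t_{\bar A/k}$ and $N^i_\infty=H^i(M_\infty)$.

**Proposition 4.1.**

(a) *There is an isomorphism $N^i_\infty[1/z]\cong T^i\otimes C^\flat$ compatible with $\varphi$ and $\mathcal G$.*

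(b) *We have $z^dN^i_\infty\subset\varphi(N_\infty^i)$, and $z^{d/p}$ kills the kernel of $\varphi$ on $N_\infty^i$.*

(c) *The group $\mathcal G$ acts trivially on $H^*(M/z)$. Up to a Frobenius twist, $M/z\simeq R\Gamma(G,\Omega^\bullet)$, compatibly with Frobenius. Moreover,*
$$H^i(M/z)\cong\bigoplus_{s+t=i}H^s(G,\Omega^t).$$

(d) *The map $H^i(M/z)\otimes_kO/z\to H^i(M_\infty/z)$ is injective. It is an almost isomorphism if $H^i(M/z)$ is finite-dimensional.*

(e) *If $H^i(G,\bar A)$ is finite-dimensional and $\epsilon>0$, then the image of $z^\epsilon\varphi(N_\infty^i)$ in $H^i(M_\infty/z)$ lies in a finitely generated submodule.*

*Proof.* (a) By (L), the cone of the map in (P4) for $A_j$ has $i$-th cohomology killed by a power of $z$ that depends only on $i$. For $R_j^m$, both sides of (P4) are obtained from those for $A_j$ by a completed tensor product with $\mathrm{Map}(G^m,\mathbb F_p)$. So the same bounds hold. After totalizing and passing to the limit, the cone of $M_\infty\to R\Gamma(\mathcal Y,\mathcal O^{\flat+})$ has each cohomology group killed by a power of $z$. Now apply Proposition 3.1(b).

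(b) This follows from (P3) for the rings $R_j^m$, because $O$ is perfect.

(c) The ring $R^m$ is $p$-torsion-free, and $R^m/p=\mathrm{Map}(G^m,k)[[u_1,\dots,u_d]]$. The coefficient ring is perfect, so the $u_i$ form a $p$-basis. Hence the cotangent complex of $R^m/p$ over $k$ is free on the $du_i$, and the Cartier isomorphism holds. Its derived de Rham complex is therefore $\mathrm{Map}(G^m,\Omega^\bullet)$. Base change along the $\mathcal G$-invariant map $B\to W$, together with (P2), gives the first two assertions.

The third is the argument of Deligne–Illusie [DI]. Since $W\to B\to B/I$ is the identity, the map $L_{R/B}\to L_{R/W}$ has a natural section. By (P1) we obtain a natural $R$-linear map $\Omega^1_{(R/p)/k}[-1]\to\mathcal D(R)/z$, for $R=R^m$, that is an isomorphism on $H^1$. Take its $t$-fold product and precompose with the antisymmetrization $\Omega^t\to(\Omega^1)^{\otimes t}$, which exists because $t\le d<p$. This gives an equivalence of cosimplicial $R^\bullet/p$-modules
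$$\bigoplus_{t=0}^d\mathrm{Map}(G^\bullet,\Omega^t)[-t]\xrightarrow{\ \sim\ }\mathcal D(R^\bullet)/z. \tag{6}$$

(d) Put $\mathcal C^t=\varprojlim_jR\Gamma(G,\Omega^t\otimes_{\bar A}A_j/p)$. Compose (6) with the map to $\mathcal D(R_j^\bullet)/z$ and extend scalars to $R_j^\bullet/p$. By (P1), the resulting map on $H^t$ is the pullback of $t$-forms. In the standard bases this is multiplication by $p^{t/j}$. So the cone has cohomology in degrees $[-1,d]$, killed by $z^{2d/j}$. Totalizing and letting $j\to\infty$ shows that
$$\bigoplus_t\mathcal C^t[-t]\to M_\infty/z \tag{7}$$
is an almost isomorphism.

To compute $\mathcal C^t$, consider the $G$-equivariant map of towers
$$f_j:(\bar A/\mathfrak m^j)\otimes_k\mathcal O_C/p\to A_j/p.$$
Forgetting $G$, both towers are graded by the degree $a$ of a monomial. For $a<j$, the map $f_j$ is multiplication by $p^{a/j}$ in the monomial bases. The transition map $A_{j'}/p\to A_j/p$ is multiplication by $p^{a(1/j-1/j')}$.

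Let $j'\ge2j$. Both transition maps from $j'$ to $j$ vanish in degrees $a\ge2j$. In degrees $a<2j$, the kernel and cokernel of $f_{j'}$ are killed by $p^{2j/j'}$. Hence every $p^\epsilon$ acts as the zero pro-morphism on the towers of kernels and cokernels. This property survives tensoring with the free module $\Omega^t$ and applying $H^s(G,-)$. So there is an almost isomorphism
$$\varprojlim_j\bigl(H^s(G,\Omega^t/\mathfrak m^j\Omega^t)\otimes_kO/z\bigr)\to H^s(\mathcal C^t). \tag{8}$$
There is no $\varprojlim^1$ term, because the spaces $H^s(G,\Omega^t/\mathfrak m^j\Omega^t)$ are finite-dimensional.

Their limit $H^s(G,\Omega^t)$ is a product of copies of $k$. The left side of (8) is the corresponding product of copies of $O/z$. The map $(\prod k)\otimes O/z\to\prod O/z$ is injective, and it is bijective for a finite product. With (6) and (7), this proves (d) up to an almost zero kernel. A free $O/z$-module has no nonzero almost zero submodule, so that kernel vanishes.

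(e) By (P3), the image of $\varphi(N_\infty^i)$ lies in the image of $H^i(\mathcal C^0)$. Apply (8) with $t=0$. ∎

## 5. Finiteness

The *width* of an $O$-module is the supremum, over its finitely generated submodules, of the minimal number of generators. Modules of finite width are closed under submodules, quotients, extensions and Frobenius twists. Since $O$ is a valuation ring, $O$ and $C^\flat$ have width one.

**Proposition 5.1.** *Each $H^i(M/z)$ is finite-dimensional over $k$.*

*Proof.* Let $\Xi^i$ be the torsion submodule of $N^i_\infty$.

*Step 1: $z^a\Xi^i=0$ for all $a>d/(p-1)$.* By Proposition 4.1(a), there is a map from a finite free $O$-module to $N_\infty^i$ that becomes an isomorphism after inverting $z$. Its cokernel is derived $z$-complete and $z$-power torsion. Such a module is killed by a single power of $z$ [Bh]. Since $\Xi^i$ injects into this cokernel, $z^a\Xi^i=0$ for some $a$.

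For $x\in\Xi^i$ we then have $\varphi(z^{a/p}x)=z^a\varphi(x)=0$. So $z^{(a+d)/p}x=0$ by Proposition 4.1(b). Iterating the substitution $a\mapsto(a+d)/p$ proves the claim. This kind of estimate is familiar for proper schemes; compare [Mi].

*Step 2: there is $c<1$ such that every $z^c\Xi^i$ has finite width.* If $d<p-1$, this is immediate from Step 1.

Let $d=p-1$. This is the only place where we use (F). It implies that $H^i(G,\bar A)$ is finite-dimensional. Put $\Xi'=\{x\in\Xi^i:\varphi(x)\in zN^i_\infty\}$. By Proposition 4.1(e), the module $z^\epsilon(\Xi^i/\Xi')$ has finite width for every $\epsilon>0$.

If $x\in\Xi'$, then $\varphi(x)\in z\Xi^i$, so $\varphi(z^\epsilon x)=0$ by Step 1. Hence $z^{d/p+\epsilon}\Xi'=0$. It follows that $z^{d/p+2\epsilon}\Xi^i$ is a quotient of $z^\epsilon(\Xi^i/\Xi')$. Take $c=d/p+2\epsilon$ with $\epsilon$ small.

*Step 3: conclusion.* The module $N_\infty^i/\Xi^i$ embeds in $T^i\otimes C^\flat$, and $z^cN_\infty^i\cap\Xi^i=z^c\Xi^i$. So $z^cN^i_\infty$ has finite width. Put $H_\infty=H^i(M_\infty/z)$ and consider
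$$0\to N_\infty^i/z\to H_\infty\to \Xi^{i+1}[z]\to0.$$
If $y\in N_\infty^i$ maps into $z^cH_\infty$, then it maps to zero in $H^i(M_\infty/z^c)$, so $y\in z^cN^i_\infty$. Thus $z^cH_\infty$ is an extension of a submodule of $z^c\Xi^{i+1}$ by a quotient of $z^cN_\infty^i$. It therefore has finite width.

By Proposition 4.1(d), any $m$ independent elements of $H^i(M/z)$ give a submodule $(O/z^{1-c})^m$ of $z^cH_\infty$. Hence $m$ is bounded. ∎

**Corollary 5.2.** *Let $N=H^i(M)$, with torsion submodule $N_{\rm tor}$.*

(a) *$N$ is finitely generated over $S$, and $z^dN\subset S\varphi(N)$.*

(b) *We have $zN_{\rm tor}=0$, and $\varphi$ is bijective on $N_{\rm tor}$. If $d<p-1$, then $N_{\rm tor}=0$.*

(c) *There is an isomorphism $N\otimes_SC^\flat\cong T^i\otimes C^\flat$ compatible with $\varphi$ and $\mathcal G$. The space $N[1/z]$ has a complete flag stable under $\varphi$ and $\mathcal G$.*

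*Proof.* The module $N$ is derived $z$-complete and $N/z\subset H^i(M/z)$. So $N$ is finitely generated. The cone of $M\otimes_SO\to M_\infty$ is therefore derived $z$-complete. It is almost zero modulo $z$ by Proposition 4.1(d), so it is almost zero. Thus $N\otimes_SO\to N^i_\infty$ is an almost isomorphism. It is injective, because its source is a finite sum of modules $O$ and $O/z^a$.

A finitely generated $S$-module is killed by $z^a$, for $a$ an integer, if its base change to $O$ is killed by every $z^{a+\epsilon}$. So (a) follows from Proposition 4.1(b). Step 1 above gives $zN_{\rm tor}=0$, and gives $N_{\rm tor}=0$ if $d<p-1$. A nonzero $x\in N_{\rm tor}$ generates a copy of $O/z$ in $N^i_\infty$. Since $d/p<1$, Proposition 4.1(b) shows that $\varphi(x)\ne0$. This proves (b).

The isomorphism in (c) follows from Proposition 4.1(a). Let $\mathcal G'=\chi^{-1}(\mu_{p-1})$, which acts trivially on $B$ and hence on $N$. By the theory of the field of norms [Wi], $\mathcal G'$ is the Galois group of the separable closure $\mathbf E\subset C^\flat$ of $k((z))$.

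The $\varphi$-module $N[1/z]$ is étale, so the $\varphi$-fixed vectors of $N\otimes C^\flat$ are defined over $\mathbf E$. Hence $N\otimes_S\mathbf E=T^i\otimes\mathbf E$. By Proposition 3.1(a), $T^i$ has a complete $\mathcal G$-stable flag $(T_a)$. By Galois descent, the spaces $(T_a\otimes\mathbf E)^{\mathcal G'}$ form the required flag. ∎

## 6. Proof of Theorem A

Let $\varphi$ be a Frobenius-semilinear operator on a finite-dimensional $k$-vector space $H$. Write $\mathrm{srk}\,H$ for its *stable rank*, the rank of $\varphi^m$ for large $m$. Stable rank is additive in short exact sequences.

The operator $\vartheta$ in the next proof is a mod $p$ form of the Sen operator of [BL].

**Lemma 6.1.** *Let $\bar N$ be a finite free $S$-module with commuting semilinear operators $\varphi$ and $\gamma$. Assume that:*

- *$\gamma$ is trivial on $\bar N/z$;*
- *$z^d\bar N\subset S\varphi(\bar N)$, where $d\le p-1$;*
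- *$\bar N[1/z]$ has a complete flag stable under $\varphi$ and $\gamma$.*

*Then the image of $(\bar N/z^2)^{\gamma}\to\bar N/z$ has dimension at most $\mathrm{srk}(\bar N/z)$.*

*Proof.* Intersect the flag with $\bar N$ to get a basis $(e_a)$ in which $\varphi$ and $\gamma$ are triangular. Write their diagonal entries as $z^{r_a}w_a$ and $1+b_az+\cdots$ respectively, with $w_a\in S^\times$ and $b_a\in k$. The second hypothesis gives $0\le r_a\le d$. Also, $\mathrm{srk}(\bar N/z)=\#\{a:r_a=0\}$.

Compare the diagonal entries of $\gamma\varphi$ and $\varphi\gamma$ modulo $z^{r_a+2}$. By (5), this gives $r_a+b_a=0$ in $k$.

The operator $\vartheta=(\gamma-1)/z$ is a $k$-linear endomorphism of $\bar N/z$, and the image in the statement is its kernel. It is triangular with diagonal entries $-r_a$. Since $r_a<p$, such an entry vanishes only if $r_a=0$. So $\dim\ker\vartheta\le\#\{a:r_a=0\}$. ∎

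*Proof of Theorem A.* The case $n=1$ is trivial and the case $n=p=2$ is in [BGH]. So we may use §§3–5. Fix $i$, and put $H=H^i(M/z)$, $N=H^i(M)$ and $\bar N=N/N_{\rm tor}$.

*Step 1: the rank of $\varphi$ on $H$ is at most $\mathrm{srk}\,H$.* Frobenius induces a $\gamma$-equivariant map $\Phi:H\to H^i(M/z^p)$ whose reduction modulo $z$ is $\varphi$. By Proposition 4.1(c), every $\Phi(x)$ is $\gamma$-invariant.

Let $x'\in H^i(M/z^2)$ be the reduction of $\Phi(x)$. Its boundary in $H^{i+1}(M)$ is $z^{p-2}$ times the boundary of $\Phi(x)$. This is zero by Corollary 5.2(b), since $p\ge3$. So $x'\in(N/z^2)^\gamma$.

It follows that $\varphi(H)\subset N/z$, and that the image of $\varphi(H)$ in $\bar N/z$ comes from $(\bar N/z^2)^\gamma$. We have an exact sequence $0\to N_{\rm tor}\to N/z\to\bar N/z\to0$. Lemma 6.1 and Corollary 5.2 now give
$$\dim\varphi(H)\le\dim N_{\rm tor}+\mathrm{srk}(\bar N/z)=\mathrm{srk}(N/z)\le\mathrm{srk}\,H.$$

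*Step 2: Frobenius is bijective on $H^i(G,\bar A)$.* Identify $H$ with $H^i(G,\Omega^\bullet)$. The Frobenius of $\bar A$ kills forms of positive degree. So $\varphi=ab$, where
$$b:H\to H^i(G,\bar A),\qquad a:H^i(G,\bar A)\to H$$
are induced by the projection $\Omega^\bullet\to\bar A$ and by $f\mapsto f^p$. The composite $ba$ is the Frobenius of $H^i(G,\bar A)$.

By Propositions 4.1(c) and 5.1, the Hodge and conjugate spectral sequences of $R\Gamma(G,\Omega^\bullet)$ both degenerate for dimension reasons. So $b$ is surjective and $a$ is injective. The operators $ab$ and $ba$ have the same stable rank. By Step 1,
$$\dim H^i(G,\bar A)=\dim\varphi(H)\le\mathrm{srk}\,H=\mathrm{srk}\,H^i(G,\bar A).$$

*Step 3: vanishing.* The decomposition $\bar A=k\oplus\mathfrak m$ is stable under $G$ and Frobenius. So Frobenius is bijective on $H^i(G,\mathfrak m)$. This space is finite-dimensional, so it injects into $H^i(G,\mathfrak m/\mathfrak m^j)$ for some $j$. Frobenius is nilpotent on the latter. Hence $H^i(G,\mathfrak m)=0$, and Lemma 1.1 finishes the proof. ∎

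## 7. Proof of Corollary C

**Part 1.** We may assume $1\le d\le p-2$. The characters $\bar\chi^{-t}$ for $0\le t\le d$ are distinct, even on $\mathcal G'$. So the spectral sequence of Proposition 3.1(a) degenerates. Pullback identifies $H^i(J,\mathbb F_p)$ with $(T^i)^{\mathcal G}$, and the dimension of this space is the number of trivial composition factors of $T^i$.

By Corollary 5.2, $N=H^i(M)$ is free and $H^i(M/z)=N/z$. Use the flag of Corollary 5.2(c) and the notation of Lemma 6.1. The $a$-th composition factor of $T^i$ is spanned by $f_ae_a$, where $f_a^{p-1}=(z^{r_a}w_a)^{-1}$. Then $f_a\in(q-1)^{-r_a}k[[q-1]]^\times$, so $\mathcal G'$ acts on this factor by $\bar\chi^{-r_a}$. The factor is therefore trivial exactly when $r_a=0$. Hence
$$\dim(T^i)^{\mathcal G}=\mathrm{srk}(N/z)=\dim H^i(G,\mathbb F_p),$$
where the last equality comes from the proof of Theorem A.

The pullback $H^i(G,\mathbb F_p)\to(T^i)^{\mathcal G}\subset N\otimes C^\flat$ factors through the free module $N$. Its composite with $N\to N/z\xrightarrow{b}H^i(G,\bar A)$ is the injection induced by $\mathbb F_p\subset\bar A$. So the pullback is injective, and it is bijective by the dimension count. We obtain ring isomorphisms
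$$H^*(G,\mathbb F_p)\xrightarrow{\sim}(T^*)^{\mathcal G}\xleftarrow{\sim}H^*(J,\mathbb F_p).$$
The second isomorphism in part 1 now follows from $H^*(G,\mathfrak m_0)=0$.

**Part 2.** For $p>n+1$, Dotto and Le Hung [DL] show that $H^*(J,\mathbb F_p)$ is exterior on classes of degrees $1,3,\dots,2n-1$. So the same is true of $H^*(G,\mathbb F_p)$; for this group see also [DL] and, for $p\gg n$, [KS]. By Lazard [La], $H^*(G,\mathbb Q_p)$ also has total dimension $2^n$. Hence $H^*(G,\mathbb Z_p)$ is torsion-free, and therefore exterior.

We have $\mathbb W\otimes H^*(\mathbb G_n,\mathbb W)=H^*(G,\mathbb W)$. So the indecomposables of $H^*(\mathbb G_n,\mathbb W)$ are free on one generator in each of these degrees. Lifting these generators gives a map from an exterior algebra, which is an isomorphism by faithful flatness. Now apply Theorem A.

**Part 3.** For $p>n+1$, the $E_2$-term of (1) vanishes unless $0\le s\le n^2$ and $2(p-1)$ divides $t$. If $2(p-1)>n^2$, there is no room for differentials, and only $t=0$ contributes to the stems from $-n^2$ to $0$. ∎
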